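\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
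\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}

\title{Non-vanishing of Central Values for $\U(n)\times\GL(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a tempered automorphic representation of a definite unitary group in any odd number $n$ of variables, attached to an imaginary quadratic field other than $\bQ(\sqrt{-2})$. We prove that the central value $L(\frac12,\pi\times f\times\xi)$ is nonzero for all but a bounded number of the Hecke eigenforms $f$ of level one and weight $k$. The bound is uniform in $k$ and in the anticyclotomic characters $\xi$ of bounded conductor whose weight dominates $k$. Thus $100\%$ of the central values in these self-dual families of degree $4n$ are nonzero. No ordinarity is assumed and no moment is computed.

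We deform the doubling integral $p$-adically, replacing its Siegel Eisenstein series by the Ikeda lift of $f$. A comparison of two primes $p$ gives a zero-one law for the vanishing of the resulting periods, and the doubling integral decides which alternative holds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Four decades after its discovery by Garrett and by Piatetski-Shapiro and Rallis \cite{Gar,PSR}, the doubling method gives a detailed picture of the critical $L$-values of unitary groups. Their algebraicity is treated in \cite{Shi}, their $p$-adic interpolation in \cite{EHLS}, and Eischen and Liu have identified the archimedean factor in the interpolation formula with the one predicted by Coates and Perrin-Riou \cite{EL}.

None of these formulas says whether a value at the center of the functional equation is zero. That question governs the existence of theta lifts and of residual representations, and conjecturally the ranks of Selmer groups. One expects almost all central values in a natural family with root number $+1$ to be nonzero. The usual approach computes moments, which typically yields at most a positive proportion, and which fails when the conductor is large compared with the size of the family. The present paper proves the expectation, with only boundedly many exceptions in each weight, for families of $L$-functions of arbitrarily large degree.

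\subsection{Pullbacks of Ikeda lifts}
Let $\cK$ be an imaginary quadratic field and $G$ a definite unitary group for $\cK$ in $n$ variables, with $n$ odd. Then $G\times G$ embeds in $H=\U(n,n)$. Given automorphic forms $\varphi\in\pi$ on $G$ and $F$ on $H$, consider
\begin{equation}\label{eq:intro}
\int_{[G\times G]}F\big((g_1,g_2)\big)\,\varphi(g_1)\,\ol{\varphi(g_2)}\,dg_1\,dg_2 .
\end{equation}
When $F$ is a Siegel Eisenstein series of large weight, this is the doubling integral. It unfolds to an absolutely convergent Euler product, which is easily made nonzero.

Ikeda \cite{Ike08} attached to each eigenform $f\in S_k(\SL_2(\bZ))$ a cusp form on $H$. Its Fourier coefficients are those of the Siegel Eisenstein series, with the Hecke eigenvalues of the elliptic Eisenstein series $E_k$ replaced by those of $f$. For this $F$ the integral \eqref{eq:intro} does not unfold, but its non-vanishing implies that of $L(\frac12,\pi\times f)$. The two cases belong to a single $p$-adic family, parametrized by all eigenforms of level one, whatever their slope.

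The parameter space may have many components, and the Eisenstein series only gives information about those which contain it. To reach the others, we show that the density of the vanishing set is a rational number whose denominator divides the order of $\PGL_2(\mathbb F_p)$, and for a suitable $p$ that of $\mathrm{PSL}_2(\mathbb F_p)$. This density does not depend on $p$. Two well chosen primes leave only the denominator $12$, and $\dim S_k(\SL_2(\bZ))\sim k/12$. So the proportion of vanishing is $0$ or $1$.

\subsection{Relationship with prior results}
For $L(\frac12,f)$ itself, mollified moments give a positive proportion of non-vanishing \cite{IS}; see \cite{Jin} for recent work on these degree two $L$-functions in level one. For a fixed form on $\GL(n)$, infinitely many non-vanishing $\GL(2)$ twists have been obtained for $n=3$ \cite{Li} and $n=4$ \cite{BLM}. Twists by characters of $\U(1)$ are treated for $n\le4$ in \cite{JZ}. In higher rank one can twist by forms of adjacent rank \cite{JN,Yang}. We know of no result in the literature that gives a positive proportion of non-vanishing $\GL(2)$ twists for a general fixed form with $n\geq5$. For $n=1$, Hsieh \cite{Hsi} proves non-vanishing with $f$ fixed and the character varying.

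Several of our ingredients have precedents. Transporting non-vanishing from non-central to central values along a $p$-adic family is the method of \cite{DJR,Eis20}, where the representation is ordinary and the twists are cyclotomic. The integrals \eqref{eq:intro} are Hermitian Miyawaki lifts \cite{Ike06,AK} on a definite group, and Hermitian Maass lifts were interpolated along Hida families in \cite{BK}. Detecting a central value through a residual representation is an idea of Ginzburg, Jiang and Rallis \cite{GJR}. Finally, the bounded error term comes from Fu's theorem on Iwasawa modules for $\SL_2$ \cite{Fu}, which rests on ideas of Ardakov and Wadsley \cite{AW}. We need a version with a parameter, and we give an elementary proof of it.

\subsection{Main results and overview of paper}
In \S\ref{sec:periods} we introduce the periods. Section \ref{sec:residue} shows that a nonzero period forces a nonzero central value. Section \ref{sec:zeroone}, which is independent of the rest, proves the zero-one law. In \S\ref{sec:interp} we interpolate the periods and obtain the following theorem.

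Let $\pi$ be an irreducible automorphic representation of $G(\bA)$. If $\pi_\infty$ has highest weight $\lambda_1\ge\dots\ge\lambda_n$, put $a_i=\lambda_i+\frac{n+1}2-i$. An automorphic character $\xi$ of $\U(1)$ has \emph{weight} $w$ if $\xi_\infty(z)=z^w$. Fix a positive integer $\mathfrak c$, and let $\Xi$ be the group of such characters that are trivial on the principal congruence subgroup of level $\mathfrak c$. Let $S$ be a finite set of primes containing those that divide $2\mathfrak c$ or ramify in $\cK$ or $\pi$. For an eigenform $f\in S_k(\SL_2(\bZ))$, let $\tau_f$ be the base change to $\GL_2(\bA_\cK)$ of the associated unitary representation. It is cuspidal, since $f$ has level one. We put
\[
L^S(s,\pi\times f\times\xi)=L^S\big(s,(\pi\otimes\xi\circ\det)\times\tau_f\big).
\]
We say that $\xi$ \emph{dominates} $k$ if
\begin{equation}\label{eq:dom}
a_n+w\ge \tfrac k2\qquad\text{or}\qquad a_1+w\le-\tfrac k2 .
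\end{equation}

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Suppose that $\cK\neq\bQ(\sqrt{-2})$, that $n$ is odd, and that $\pi$ is tempered at every prime. There is a constant $C=C(\pi,\mathfrak c)$ with the following properties.
\begin{enumerate}
\item For every $k$ and every $\xi\in\Xi$ that dominates $k$, at most $C$ normalized eigenforms $f\in S_k(\SL_2(\bZ))$ have $L^S(\frac12,\pi\times f\times\xi)=0$.
\item For every $k$, all but at most $C$ of these eigenforms have $L^S(\frac12,\pi\times f\times\xi)\neq0$ for all but finitely many $\xi\in\Xi$.
\end{enumerate}
\end{thm}

The endoscopic classification, which is not used for the theorem, turns it into a statement about general linear groups. Write $\tilde\xi(x)=\xi(x/\bar x)$.

\begin{coro}\label{coro:GL}
Let $\cK\neq\bQ(\sqrt{-2})$. Let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_n(\bA_\cK)$ with archimedean parameter $\bigoplus_i(z/\bar z)^{a_i}$, for integers $a_1>\dots>a_n$. Here $n$ is arbitrary, but if $n\equiv2\bmod 4$ assume that $\Pi$ is square-integrable at some non-split finite place. Then the number of normalized eigenforms $f\in S_k(\SL_2(\bZ))$ with $L(\frac12,(\Pi\otimes\tilde\xi)\times\tau_f)=0$ is bounded, uniformly in $k$ and in the $\xi\in\Xi$ satisfying \eqref{eq:dom}.
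\end{coro}

By \cite{NT}, this applies for example to every even symmetric power of a non-CM elliptic curve over $\bQ$. Since the exceptions are bounded, it also gives simultaneous non-vanishing for any finite set of such $\Pi$.

Our method has limits. It says nothing outside the range \eqref{eq:dom}, the constant $C$ is not explicit, and the level of $f$ must be one. The field $\bQ(\sqrt{-2})$ is excluded because we need a split prime congruent to $5$ modulo $8$.

\section{The periods for studying central $L$-values}\label{sec:periods}
\subsection{The unitary groups}
Let $\cK=\bQ(\delta)\subset\bC$ have discriminant $-D$, where $\delta=i\sqrt D$. Write $g^*={}^t\bar g$. Since $n$ is odd, we may take $G=\{g:g^*g=1_n\}$. Let
\[
H=\{h:h^*Jh=J\},\qquad J=\begin{pmatrix}0&-1_n\\1_n&0\end{pmatrix},
\]
and let $H^1\subset H$ be the kernel of the determinant. The Siegel parabolic $Q$ consists of the products $u(x)m(t)$, where $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ with $x\in\Her_n$ and $m(t)=\mathrm{diag}(t,t^{*-1})$. Integral points are defined by the lattice $\cO_\cK^{2n}$.

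The space $\cK^{2n}$ is the orthogonal sum of the anisotropic subspaces
\[
V_1=\{(\delta v,v):v\in\cK^n\},\qquad V_2=\{(-\delta v,v):v\in\cK^n\}.
\]
This identifies $G\times G$ with $\U(V_1)\times\U(V_2)\subset H$, and $(g,g)=m(g)$. The group $G(\bR)\times G(\bR)$ is the stabilizer of the point $\delta1_n$ of the Hermitian upper half space. We write $R$ for right translation.

\subsection{Taylor coefficients at the CM point}
For an even integer $\kappa$ and $g=\left(\begin{smallmatrix}A&B\\C&D'\end{smallmatrix}\right)\in H(\bR)$, put
\[
(F|g)(Z)=\det(g)^{\kappa/2}\det(CZ+D')^{-\kappa}F(gZ).
\]
A \emph{form of weight} $\kappa$ is a family $\FF=(F_h)_{h\in H(\bA_f)}$ of holomorphic Hermitian modular forms, right invariant under an open compact subgroup, with $F_{\gamma h}=F_h|\gamma^{-1}$ for $\gamma\in H(\bQ)$. By strong approximation, $F_h$ determines $F_{hh'}$ for all $h'\in H^1(\bA_f)$.

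For a polynomial $P$ on $M_n(\bC)$, let $P(\partial)$ be the constant coefficient operator with $P(\partial)e^{\tr TW}=P(T)e^{\tr TW}$, and put
\[
\langle P,F\rangle=P(\partial)\Big[\det(1+W)^{-\kappa}F\big(\delta(1-W)(1+W)^{-1}\big)\Big]_{W=0}.
\]
An element $(u_1,u_2)\in G(\bR)\times G(\bR)$ acts by $W\mapsto u_2Wu_1^{-1}$, and
\begin{equation}\label{eq:Kaction}
\langle P,F|(u_1,u_2)\rangle=(\det u_2/\det u_1)^{\kappa/2}\,\big\langle P(u_1^{-1}\,\cdot\,u_2),F\big\rangle .
\end{equation}
The function $\FF_P(gh)=\langle P,F_h|g\rangle$, for $g\in H(\bR)$ and $h\in H(\bA_f)$, is an automorphic form. It is obtained from the usual adelic function of $\FF$ by the weight raising (Maass--Shimura) operator with symbol $P$. So it lies in the automorphic representation generated by $\FF$.

\subsection{Ikeda lifts}\label{sec:ikeda}
For nondegenerate $T\in\Her_n$ put $\gamma(T)=(-D)^{(n-1)/2}\det T$. Let $F_\ell(T,X)\in\bZ[X]$ be the polynomial part of the local Siegel series at $\ell$, taken to be zero unless $T$ is semi-integral, and put
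\[
\tilde F_\ell(T,X)=X^{\ord_\ell\gamma(T)}F_\ell(T,\ell^{-n}X^{-2}).
\]
As $n$ is odd, $\tilde F_\ell(T,X^{-1})=\tilde F_\ell(T,X)$ \cite[\S2]{Ike08}. For $h\in H(\bA_f)$, write $h\in u(x)m(t)H(\hat\bZ)$ and put $c(h)=|\det t|_{\bA_\cK}^{-1}\in\bQ_{>0}$. Let $\mathbf e$ be the character of $\bQ\backslash\bA$ with $\mathbf e(y)=e^{2\pi iy}$ on $\bR$.

Let $f$ be a normalized eigenform of level one and weight $k$, with eigenvalues $a_\ell(f)$. Put
\[
b_\ell(f)=\ell^{1-k/2}a_\ell(f)=\ell^{1/2}(\alpha_\ell+\alpha_\ell^{-1}),\qquad\kappa=k+n-1 .
\]
We use the following theorem of Ikeda \cite[\S\S5, 13, 18]{Ike08}; see also \cite{Yam}. \emph{If $f$ is cuspidal, there is an $H(\hat\bZ)$-invariant cusp form $\FF_f$ of weight $\kappa$ whose component at $h$ has Fourier coefficient}
\begin{equation}\label{eq:ikeda}
\mathbf e(\tr Tx)\,c(h)^{-n/2}\,|\gamma(T)|^{(k-1)/2}\prod_\ell\tilde F_\ell(t_\ell^*Tt_\ell,\alpha_\ell)
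\end{equation}
\emph{at each $T>0$. It is a Hecke eigenform, and at almost all places its standard base change has the Satake parameters of} $\boxplus_{i=1}^{n}\tau_f|\det|^{(n+1)/2-i}$.

If $f=E_k$ and $k>n+1$, we let $\FF_f$ be the Siegel Eisenstein series of level one and weight $\kappa$. Up to a nonzero constant, its coefficients at $T>0$ are also given by \eqref{eq:ikeda}; the computation is recalled in Lemma \ref{lem:eis}.

\begin{lem}\label{lem:B}
After rescaling $\FF_f$, the coefficient \eqref{eq:ikeda} equals $\det(T)^{k/2}B_{h,T}(b(f))$, where $B_{h,T}$ is a polynomial in variables $b_\ell$ that does not depend on $k$ or $f$. Suppose that $p\nmid 2D$, $h_p=1$ and $T\in\GL_n(\cO_\cK\otimes\bZ_p)$. Then $B_{h,T}$ does not involve $b_p$, and it has coefficients in $\bZ_{(p)}[\zeta]$ for a root of unity $\zeta$ depending only on $h$. If $\chi$ is the quadratic character modulo $p$, then
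\begin{equation}\label{eq:parity}
B_{h,T}\big((\chi(\ell)b_\ell)_\ell\big)=\chi\big(|\gamma(T)|\,c(h)\big)\,B_{h,T}(b).
\end{equation}
\end{lem}
\begin{proof}
Let $e_\ell=\ord_\ell(\gamma(T)c(h))$. Then $\tilde F_\ell(t_\ell^*Tt_\ell,X)$ is a polynomial in $X+X^{-1}$ over $\bZ[1/\ell]$ with the parity of $e_\ell$. Its value at $\alpha_\ell$ is therefore $\ell^{e_\ell/2}q_\ell(b_\ell)$, where $q_\ell\in\bZ[1/\ell][b_\ell]$ has the parity of $e_\ell$. Since $\prod\ell^{e_\ell}=|\gamma(T)|c(h)$, we can take
\[
B_{h,T}=\mathbf e(\tr Tx)\,c(h)^{(1-n)/2}\prod_\ell q_\ell(b_\ell).
\]
This vanishes unless $T$ lies in a lattice depending only on $h$, which bounds the order of $\mathbf e(\tr Tx)$. Under the hypotheses at $p$ we have $q_p=1$.
\end{proof}

\subsection{The periods}\label{sec:defper}
Write $\pi_\infty=\rho\otimes\det^{\lambda_n}$, where $\rho$ is a polynomial representation of $\GL_n(\bC)$ that is unitary on $G(\bR)$. Fix a nonzero pure tensor $\varphi\in\pi$, spherical outside $S$, whose archimedean component is a unit vector $v$. The polynomial $P(T)=(\rho(T)v,v)$ is homogeneous, say of degree $d$, and it is positive on positive definite matrices.

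Let $\cP$ be a finite set of split primes outside $S$. Let $\psi$ be an automorphic character of $\U(1)$ of weight $M>0$ that is trivial on the maximal compact subgroup of $\U(1)(\bA_f)$. Both are chosen in \S\ref{sec:choices}. Put $\pi_r=\pi\otimes\psi^r\circ\det$ and $\varphi_r=\varphi\cdot\psi^r\circ\det$. Call $(k,r)$ \emph{admissible} if $k\geq 4$ is even and
\begin{equation}\label{eq:j}
j=a_n+Mr-\tfrac k2\ \geq 0 .
\end{equation}
For admissible $(k,r)$ and $\FF$ of weight $\kappa=k+n-1$, define
\[
I_r(\FF)=\int_{[G\times G]}\FF_{P\det^j}\big((g_1,g_2)\big)\,\varphi_r(g_1)\,\ol{\varphi_r(g_2)}\,dg_1\,dg_2 .
\]

\begin{lem}\label{lem:finite}
Let $\sigma\in\bC[H(\bQ_S)]$, and let $\cU\subset H(\bA_f)$ be an open compact subgroup. There are finitely many $h_i\in H(\bA_f^\cP)$, $x_i\in\U(1)(\bA_f^\cP)$ and homogeneous polynomials $P_i$ of degree $d$ such that
\[
I_r(R(\sigma)\FF)=\sum_i\psi(x_i)^r\,\langle P_i{\det}^j,F_{h_i}\rangle
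\]
for all admissible $(k,r)$ and all $\cU$-invariant $\FF$ of weight $\kappa$.
\end{lem}
\begin{proof}
Choose an open compact $\cU'\subset G(\bA_f)$ that fixes $\varphi$, such that $\cU'\times\cU'$ fixes all the $R(\sigma)\FF$. By weak approximation, the finite set $G(\bQ)\backslash G(\bA_f)/\cU'$ has representatives in $G(\bA_f^\cP)$. So $I_r$ is a fixed linear combination, over pairs $(y_1,y_2)$ of representatives, of integrals over $G(\bR)\times G(\bR)$. We have $\kappa/2+j-Mr=\lambda_n$. By \eqref{eq:Kaction}, the term for $(y_1,y_2)$ is $\psi(\det y_1/\det y_2)^r\langle P'\det^j,(R(\sigma)\FF)_{(y_1,y_2)}\rangle$, where
\[
P'(T)=\iint(\det u_2/\det u_1)^{\lambda_n}P(u_1^{-1}Tu_2)\,\varphi(u_1y_1)\,\ol{\varphi(u_2y_2)}\,du_1\,du_2
\]
does not depend on $(k,r)$. It remains to expand $\sigma$.
\end{proof}

\section{Residues of Eisenstein series}\label{sec:residue}
In this section $f$ is cuspidal and $\tau=\tau_f$, so $\tau\cong\tau^\vee\cong\tau^c$. Our reference for Eisenstein series is \cite{MW}. Recall that for the Eisenstein series induced from a cuspidal representation $\tau|\det|^s\otimes\Sigma$ of a maximal Levi subgroup of a unitary group, the unramified places contribute
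\begin{equation}\label{eq:GK}
\frac{L^S(s,\Sigma\times\tau)\,L^S(2s,\tau,\mathrm{As}^\pm)}{L^S(s+1,\Sigma\times\tau)\,L^S(2s+1,\tau,\mathrm{As}^\pm)}
\end{equation}
to the intertwining operator. The poles in $\mathrm{Re}\,s>0$ are real and simple. Each Asai $L$-function is the product of a twisted adjoint $L$-function of $f$ and a Dirichlet $L$-function, so it has at most a simple pole at $1$. Since $\tau\cong\tau^c$, replacing $\Sigma$ by its contragredient does not change $L^S(s,\Sigma\times\tau)$.

\subsection{A small residual representation}
Let $\Sigma$ be an irreducible summand of the cuspidal representation generated by $\FF_f$. Let $X\oplus X^*$ be a sum of two hyperbolic planes, with $X$ isotropic of dimension $2$, and put
\[
H'=\U(V_1\oplus V_2\oplus X\oplus X^*)\ \supset\ H_1=\U(V_2\oplus X\oplus X^*).
\]
The stabilizers of $X$ in these groups have Levi factors $\GL_{2/\cK}\times H$ and $\GL_{2/\cK}\times G$. Call their unipotent radicals $N$ and $N_1$. The square roots of their modulus characters are $|\det|^{n+1}$ and $|\det|^{(n+2)/2}$.

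We have $L^S(s,\Sigma\times\tau)=\prod_{i=1}^nL^S(s+\frac{n+1}2-i,\tau\times\tau)$. So \eqref{eq:GK} has a pole at $s_0=\frac{n+1}2$. A local intertwining operator does not vanish identically at any point, so the Eisenstein series on $H'$ has a pole at $s_0$. Its residues have the negative exponent $-s_0$, hence are square-integrable. Let $\Sigma'$ be an irreducible summand of the space of residues. It has three properties.
\begin{enumerate}
\item[(a)] The constant terms $\cE_N$ of the $\cE\in\Sigma'$, restricted to the Levi factor, fill out the space $\tau|\det|^{n+1-s_0}\otimes\Sigma$. Indeed, they form a nonzero submodule of it.
\item[(b)] The constant term of each $\cE\in\Sigma'$ along the stabilizer of an isotropic line is zero, by the cuspidal support.
\item[(c)] At almost every split prime $\ell$, the representation $\Sigma'_\ell$ of $\GL_{2n+4}(\bQ_\ell)$ is unramified with Satake parameters $\alpha_\ell^{\pm1}\ell^{(n+3)/2-i}$, $1\le i\le n+2$. So it is a subquotient of a representation induced from a character of the parabolic of type $(n+2,n+2)$.
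\end{enumerate}

\begin{lem}\label{lem:small}
For $\cE\in\Sigma'$ we have $\cE_{N_1}=\cE_N$. The constant term of $\cE|_{H_1}$ along the stabilizer of an isotropic line is zero.
\end{lem}
\begin{proof}
The group $N_1$ is normal in $N$, with abelian quotient $\Hom(V_1,X)$. So $\cE_{N_1}$ is the sum of the Fourier coefficients of $\cE$ along $N$ for the characters $\mathbf e_x$ indexed by $x\in\Hom(X,V_1)$. Let $x\neq0$. Since $V_1$ is anisotropic, the Gram matrix of $x$ is nonzero.

Take $\ell$ as in (c). Then $N(\bQ_\ell)$ is the unipotent group attached to a decomposition $X_1\oplus X_0\oplus X_2$ with dimensions $(2,2n,2)$. Its abelianization is $\Hom(X_0,X_1)\oplus\Hom(X_2,X_0)$. On this, $\mathbf e_x$ is given by $(u_1,u_2)\mapsto\mathbf e(\tr u_1x_1+\tr u_2x_2)$, for maps $x_1:X_1\to X_0$ and $x_2:X_0\to X_2$. Up to a nonzero scalar, $x_2x_1$ is the Gram matrix, so it is nonzero.

We claim that $\mathbf e_x$ is nontrivial on the stabilizer in $N(\bQ_\ell)$ of every subspace $L$. After moving $L$ by $N(\bQ_\ell)$, we may assume $L=L_1\oplus L_0\oplus L_2$ with $L_i\subset X_i$. Triviality on all $u_1$ with $u_1L_0\subset L_1$ gives $x_1X_1\subset L_0$. Triviality on all $u_2$ with $u_2L_2\subset L_0$ gives $x_2L_0=0$. Together these give $x_2x_1=0$, which proves the claim.

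By the localization principle \cite[\S6]{BZ}, applied to the action of $N(\bQ_\ell)$ on the Grassmannian, the induced representation in (c) has zero $\mathbf e_x$-twisted Jacquet module. By exactness so does $\Sigma'_\ell$. Thus only $x=0$ contributes, and $\cE_{N_1}=\cE_N$. The same argument applies with $X$ replaced by a line, and then (b) gives the second assertion.
\end{proof}

\subsection{From periods to central values}
\begin{prop}\label{prop:residue}
Let $\pi$ be tempered. Suppose that $\int_{[G]}F'((1,g))\ol{\varphi'(g)}\,dg\neq0$ for some $\varphi'\in\pi$ and some $F'$ in the representation generated by $\FF_f$. Then $L^S(s,\pi\times\tau)$ does not vanish at $s=\frac12$.
\end{prop}
\begin{proof}
We may assume that $F'$ lies in an irreducible summand $\Sigma$. By (a), choose $\cE\in\Sigma'$ whose constant term restricts on the Levi factor to the product of $F'$ and a nonzero form on $\GL_2$. Put $\Phi=\cE|_{H_1(\bA)}$, a function of uniform moderate growth. Since
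\[
n+1-s_0=\tfrac{n+2}2-\tfrac12,
\]
Lemma \ref{lem:small} shows that $\Phi_{N_1}$ lies in the normalized induction of $\tau|\det|^{-1/2}$ tensored with the automorphic forms on $G$. It pairs nontrivially with $\phi_{1/2}$ for some standard section $\phi_s$ of the induction of $\tau|\det|^s\otimes\pi$.

The group $H_1$ has $\bQ$-rank $2$, and by the lemma the constant terms of $\Phi$ along the other two proper standard parabolics vanish. Hence $\Phi-\Phi_{N_1}$ is rapidly decreasing on Siegel sets \cite[\S I.2]{MW}. As $\Phi_{N_1}$ is cuspidal on $\GL_2$ and has negative exponent, $\Phi$ is square-integrable.

For $A$ the Mellin transform of a function in $C_c^\infty(\bR_{>0})$, let $\theta_A=\int_{\mathrm{Re}\,s\gg0}A(s)E(\phi_s)\,ds$ be the pseudo-Eisenstein series on $H_1$. Unfolding gives $(\theta_A,\Phi)=c\,A(\frac12)$ with $c\neq0$. Let $s_1,\dots,s_m$ be the poles in $\mathrm{Re}\,s>0$ of the intertwining operator applied to $\phi_s$. Langlands' scalar product formula, with the contour moved to the imaginary axis \cite[\S\S II.2, IV.3]{MW}, gives
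\[
|A(\tfrac12)|^2\ll\|\theta_A\|^2\ll\int_{\bR}|A(iy)|^2dy+\sum_{\nu}|A(s_\nu)|^2 .
\]
Suppose that no $s_\nu$ equals $\frac12$. Take $A(s)=A_0(s)e^{t(s-1/2)}$, with $A_0(\frac12)=1$ and $A_0(s_\nu)=0$ for all $\nu$. The right side tends to $0$ as $t\to\infty$, a contradiction. So the intertwining operator has a pole at $\frac12$.

The local operators are holomorphic for $\mathrm{Re}\,s>0$, because $\tau$ and $\pi$ are tempered. So \eqref{eq:GK}, with $\pi$ in place of $\Sigma$, has a pole at $\frac12$. Its denominator is an absolutely convergent Euler product there, and the Asai factor in the numerator has at most a simple pole. Hence $L^S(s,\pi\times\tau)$ has no zero at $\frac12$.
\end{proof}

\section{A zero-one law for eigenforms of level one}\label{sec:zeroone}
Let $p\ge5$, and fix an isomorphism $\iota_p:\bC\cong\ol\bQ_p$. Let $\mathbb W=W(\ol{\mathbb F}_p)$, and let $\cO\subset\bC_p$ be the ring of integers of a finite extension of $\mathbb W[1/p]$. Put $K=\PGL_2(\bZ_p)$ and $\Delta=1+p\bZ_p$. Let $K^+\subset K$ be the image of $\SL_2(\bZ_p)$, and let $K_1$ be the kernel of reduction modulo $p$, which we regard as a subgroup of $\SL_2(\bZ_p)$.

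For even $k\ge4$, let $V_k$ be the space of polynomials over $\cO[1/p]$ of degree at most $m=k-2$, with the action
\[
(gP)(z)=\det(g)^{-m/2}(bz+d)^mP(z\cdot g),\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix},\quad z\cdot g=\frac{az+c}{bz+d}.
\]
Let $V_{k,r}$ be $V_k$ with $u\in\Delta$ acting by $u^r$. We say that an estimate holds \emph{for almost all $r$} if it holds for all $k$ and all integers $r$ outside a finite set, with a constant independent of both.

\subsection{Iwasawa modules and symmetric powers}
Let $K'$ be $K$ or $K^+$, and put $\Lambda=\cO[[K'\times\Delta]]$ and $\Lambda_1=\cO[[K_1\times\Delta]]$. We use the following facts \cite{Laz,Bru}. The ring $\Lambda_1$ is a local Noetherian domain, so it has a skew field of fractions, which defines the rank $\rk$ of a module or a matrix. The ring $\Lambda$ is Noetherian, and it has finite global dimension because $K$ has no element of order $p$. Finally, $K_1$ is a Poincar\'e duality group of dimension $3$, so that
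\begin{equation}\label{eq:ext}
\Ext^1_{\Lambda_1}(\cO[[\Delta]],\Lambda_1)=0 .
\end{equation}
Without the factor $\Delta$, the next lemma is a case of \cite[Theorem 1.4]{Fu}.

\begin{lem}\label{lem:kernel}
If $\mu\in\Lambda_1$ is nonzero, then $\dim\ker(\mu\,|\,V_{k,r})=O(1)$ for almost all $r$.
\end{lem}
\begin{proof}
Write $\Lambda_1=\cO[[K_1]][[Y]]$, so that $\mu$ acts through the measure $\mu(y)$ on $K_1$, with $y=(1+p)^r-1$. Some image of $\mu$ in a finite free $\cO[[Y]]$-module is nonzero. So $\mu$ is divisible by only finitely many factors $Y-y$ with $y\in p\bZ_p$. After removing them, we may assume that $\mu(y)\neq0$ for all $y\in p\bZ_p$.

By Taylor's formula, $\mu(y)P=\sum_{i\geq 0}e_iP^{(i)}$, where
\[
e_i(z)=\frac1{i!}\int_{K_1}(bz+d)^m\,(z\cdot g-z)^i\,d\mu(y)(g).
\]
These are elements of the Tate algebra in $z$, defined for all $(m,y)\in\bZ_p\times p\bZ_p$. They satisfy $\|e_i\|\le|p^i/i!|\to0$, and they depend continuously on $(m,y)$, uniformly in $i$.

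They are not all zero. Indeed, let $z$ be integral of degree at least $3$ over $\bQ_p$. Then $g\mapsto z\cdot g$ is injective on $K_1$. By the $p$-adic Stone--Weierstrass theorem, the functions $(bz+d)^m(z\cdot g-z)^i$ span a dense subspace of $C(K_1,\bC_p)$, and $\mu(y)$ cannot kill them all.

Fix $(m,y)$. Let $\eta=\max\|e_i\|$, and let $I$ be the largest index with $\|e_I\|=\eta$. Both are locally constant in $(m,y)$, so by compactness $I$ is bounded. Choose $z_0\in\cO_{\bC_p}$ with $|e_I(z_0)|=\eta$. It suffices to show that a nonzero polynomial $P$ over $\bC_p$ with $\sum e_iP^{(i)}=0$ cannot vanish to order $I$ at $z_0$, for then the kernel has dimension at most $I$.

Suppose it does. Let $i_0\ge I$ be the least index at which $|P^{(i)}(z_0)|$ is maximal. Differentiating $i_0-I$ times gives
\[
\sum_{i,\nu}\binom{i_0-I}{\nu}e_i^{(\nu)}(z_0)\,P^{(i+i_0-I-\nu)}(z_0)=0 .
\]
The term $(i,\nu)=(I,0)$ has absolute value $\eta|P^{(i_0)}(z_0)|$. Terms with $i>I$ are smaller because $\|e_i^{(\nu)}\|<\eta$. The remaining terms are smaller because they involve a derivative of order less than $i_0$. This is a contradiction.
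\end{proof}

\begin{prop}\label{prop:rank}
For a finitely generated right $\Lambda$-module $\mathcal N$ and almost all $r$,
\[
\dim \mathcal N\otimes_\Lambda V_{k,r}=\frac{\rk \mathcal N}{[K':K_1]}\,k+O(1).
\]
\end{prop}
\begin{proof}
By the Ore condition, a matrix over $\Lambda_1$ can be put in echelon form by permuting rows, adding left multiples of rows, and multiplying rows by nonzero elements. Apply Lemma \ref{lem:kernel} to these elements and to the pivots. We find that a matrix of rank $\varrho$ induces a map of rank $\varrho k+O(1)$ between sums of copies of $V_{k,r}$.

Let $\mathcal Q_\bullet\to\mathcal N$ be a finite resolution by finitely generated projective $\Lambda$-modules. They are free over $\Lambda_1$, so the homology of $\mathcal Q_\bullet\otimes_{\Lambda_1}V_{k,r}$ in positive degrees has dimension $O(1)$. The same then holds for its direct summand $\mathcal Q_\bullet\otimes_\Lambda V_{k,r}$. Taking Euler characteristics reduces us to the case where $\mathcal N$ is projective.

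In that case the dimension can be computed over the residue field of $\cO$. The group $K_1\times\Delta$ acts trivially on the reduction $\bar V$ of the standard lattice in $V_{k,r}$. So the dimension is the inner product of the Brauer character of $\bar V$ with that of a fixed projective representation of $K'/K_1$ of dimension $\rk\mathcal N$. The identity contributes $\rk\mathcal N\cdot(k-1)/[K':K_1]$. At any other $p$-regular element, the character of $\bar V$ is $\sum_{|i|\le m/2}\zeta^i$ for a root of unity $\zeta\ne1$, which is bounded.
\end{proof}

\subsection{$p$-adic Hecke functions}
Let $\cF_k$ be the set of normalized cuspidal eigenforms of level one and weight $k$, together with $E_k$ if $4\mid k$. Let $E/\bQ_p$ be finite. An element $\beta$ of the polynomial ring $\cO_E[\Delta][b_\ell:\ell\neq p]$ has a value $\beta(f,r)$ for $f\in\cF_k$ and $r\in\bZ$, given by $[u]\mapsto u^r$ and $b_\ell\mapsto\iota_pb_\ell(f)$.

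Let $\cT$ be a set and $\ev:\bZ_p^{\cT}\to\mathbb W$ a $\bZ_p$-linear map, which we extend to $\ol\bQ_p\otimes\bZ_p^\cT\to\bC_p$. Given elements $\beta_T$, $T\in\cT$, of the ring above, we call
\[
\theta(f,r)=\ev\big((\beta_T(f,r))_{T\in\cT}\big)
\]
a \emph{$p$-adic Hecke function}. If $p\equiv1\bmod4$ and $\chi$ is the quadratic character modulo $p$, we obtain its \emph{twist} $\theta^\chi$ by substituting $\chi(\ell)b_\ell$ for $b_\ell$ in every $\beta_T$.

The group $\Gamma=\PGL_2(\bZ)$ is an amalgam of groups of orders $4$ and $6$ over a group of order $2$. Let $e_4,e_6,e_2\in\bZ_p[\Gamma]$ be the averaging idempotents of these groups. For any $\bZ_p[\Gamma]$-module $V$, the Mayer--Vietoris sequence gives
\begin{equation}\label{eq:H1}
H^1(\Gamma,V)=e_2V/(e_4V+e_6V).
\end{equation}
By the Eichler--Shimura isomorphism, $H^1(\Gamma,V_k)\otimes\bC_p$ is a direct sum of lines indexed by $\cF_k$, and $T_\ell$ acts on the line of $f$ by $\iota_pb_\ell(f)$. (The element $\mathrm{diag}(-1,1)$ acts on the Eisenstein class of $\SL_2(\bZ)$ by $(-1)^{k/2}$.)

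\begin{lem}\label{lem:lift}
Let $\theta$ be a $p$-adic Hecke function, and suppose $\cO\supset\cO_E$. There is $\mathbf a\in e_2\cO[[K\times\Delta]]e_2$ that induces an endomorphism of each $H^1(\Gamma,V_{k,r})$ through \eqref{eq:H1}, acting on the line of $f$ by $\theta(f,r)$. If $p\equiv 1\bmod 4$, its image $\mathbf a^\chi$ under the automorphism $g\mapsto\chi(\det g)g$ does the same for $\theta^\chi$.
\end{lem}
\begin{proof}
The operator $T_\ell$ acts on $H^1(\Gamma,V)$ functorially in the $\bZ_p[\PGL_2(\bZ_{(p)})]$-module $V$. Take for $V$ the group ring itself, and write $T_\ell[e_2]=[t_\ell]$. By functoriality, $T_\ell[v]=[t_\ell v]$ for every $V$ and every $v\in e_2V$. We may assume $t_\ell=e_2t_\ell e_2$. If $p\equiv1\bmod 4$, then $\Gamma$ preserves the grading of the group ring by $\chi\circ\det$, and $T_\ell$ shifts it by $\chi(\ell)$. So we may also assume $t_\ell^\chi=\chi(\ell)t_\ell$.

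Lift $\beta_T$ to $\tilde\beta_T\in e_2\cO_E[K\times\Delta]e_2$ by substituting $t_\ell$ for $b_\ell$, in a fixed order, and $e_2$ for $1$. In the group ring of each finite quotient of $K\times\Delta$, apply $\ev$ to the coefficients of the family $(\tilde\beta_T)_T$. The results are compatible and define $\mathbf a$. The matrix of $\mathbf a$ on $V_{k,r}$ is obtained by applying $\ev$ to the entries of the matrices of the $\tilde\beta_T$, as one checks modulo each power of $p$. Every $\tilde\beta_T$ preserves $e_4V_{k,r}+e_6V_{k,r}$ and acts on the line of $f$ by $\beta_T(f,r)$. The lemma follows from the linearity of $\ev$.
\end{proof}

\subsection{Comparing two primes}
\begin{thm}\label{thm:zeroone}
Let $p_1\equiv1\bmod4$ and $p_2\geq5$ be primes such that
\begin{equation}\label{eq:gcd}
\gcd\big(\tfrac12p_1(p_1^2-1),\ p_2(p_2^2-1)\big)=12 .
\end{equation}
Let $\Theta_1=\theta\theta^\chi$ for a $p_1$-adic Hecke function $\theta$, and let $\Theta_2$ be a product of two $p_2$-adic Hecke functions. Let $\cW$ be a set of pairs $(k,r)$ in which $k$ is unbounded and each $r$ occurs finitely often. Suppose that $\Theta_1(\cdot,r)$ and $\Theta_2(\cdot,r)$ vanish at the same cusp forms in $\cF_k$ whenever $(k,r)\in\cW$.

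Then either $\Theta_1$ vanishes identically, Eisenstein series included, or
\[
z(k,r)=\#\{f\in\cF_k:\Theta_1(f,r)=0\}
\]
is bounded on $\cW$.
\end{thm}
\begin{proof}
At $p_1$, take $K'=K^+$, which contains $\Gamma$, and put $\mathbf b=\mathbf a\mathbf a^\chi+\mathbf a^\chi\mathbf a$. This element is invariant under the twist, so it lies in $\Lambda=\cO[[K^+\times\Delta]]$. It acts on the line of $f$ by $2\Theta_1(f,r)$. At $p_2$, take $K'=K$, and let $\mathbf b$ be the product of the two elements given by Lemma \ref{lem:lift}. In both cases put
\[
\mathcal N_0=e_2\Lambda/(e_4\Lambda+e_6\Lambda),\qquad\mathcal N=e_2\Lambda/(e_4\Lambda+e_6\Lambda+\mathbf b\Lambda).
\]
Then $\mathcal N_0\otimes_\Lambda V_{k,r}=H^1(\Gamma,V_{k,r})$, and $\mathcal N\otimes_\Lambda V_{k,r}$ is the cokernel of $\mathbf b$ on this space.

Only finitely many pairs in $\cW$ have an exceptional $r$. So Proposition \ref{prop:rank}, at either prime, gives $z(k,r)=\nu k+O(1)$ on $\cW$, with $\nu=\rk\mathcal N/[K':K_1]$. As $k$ is unbounded, $\nu$ is the same for both primes. The two indices $[K':K_1]$ are the integers in \eqref{eq:gcd}, so $12\nu\in\bZ$. Since $\#\cF_k=k/12+O(1)$, either $\nu=0$ or $\nu=\frac1{12}$.

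Suppose $\nu=\frac1{12}$, and work at $p_1$. Then $\rk\mathcal N=\rk\mathcal N_0$, so the class of $\mathbf b$ in $\mathcal N_0$ is $\Lambda_1$-torsion. We show that $\mathcal N_0$ is torsion-free. Apply $\Hom_{\Lambda_1}(-,\Lambda_1)\cong\Hom_\Lambda(-,\Lambda)$ to its projective presentation. This gives the map $\Lambda e_2\to\Lambda e_4\oplus\Lambda e_6$, which is the cellular chain complex of the tree of $\Gamma$ tensored with $\Lambda$. Its cokernel is therefore $\mathcal C=\Lambda\otimes_{\cO[\Gamma]}\cO$. As $\Gamma$ is finitely generated and dense in $K^+$, we have $\mathcal C=\cO[[\Delta]]$. The kernel of the map from $\mathcal N_0$ to its bidual is $\Ext^1_{\Lambda_1}(\mathcal C,\Lambda_1)$, which is zero by \eqref{eq:ext}. So $\mathcal N_0$ is torsion-free.

Hence $\mathbf b\in e_4\Lambda+e_6\Lambda$. So $\mathbf b$ kills every $H^1(\Gamma,V_{k,r})$, and $\Theta_1$ vanishes identically.
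\end{proof}

\section{The interpolation}\label{sec:interp}
\subsection{$p$-adic differential operators}
We need the comparison of Maass--Shimura operators with $p$-adic theta operators at ordinary CM points. It is due to Katz for $n=1$ \cite{Kat} and to Eischen in general \cite{Eis12}; see also \cite{EFMV,EHLS}. We state it for our CM point. Let $\cT=\Her_n(\bQ)$.

\begin{prop}\label{prop:katz}
Let $p\nmid2D$ be split in $\cK$, and fix $\iota_p$. For a suitable square root $\delta_p\in\bZ_p$ of $-D$, the element
\[
\varsigma_p=\begin{pmatrix}\delta_p1_n&-\frac12 1_n\\1_n&\frac1{2\delta_p}1_n\end{pmatrix}\in H^1(\bZ_p)
\]
has the following property. Let $\cU\subset H(\bA_f)$ be an open compact subgroup containing $u(\Her_n(\bZ_p))$. There are $c_1,c_2\in\bC_p^\times$ and a $\bZ_p$-linear map $\ev:\bZ_p^\cT\to\mathbb W$ such that
\[
\iota_p\langle P,F_{\varsigma_p}\rangle=c_1^\kappa\,c_2^{\deg P}\,\ev\Big(\big(\iota_p(a(T)P(T))\big)_T\Big)
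\]
for every homogeneous polynomial $P$ and every $\cU$-invariant form $\FF$ of even weight $\kappa$, where $F_1(Z)=\sum a(T)e^{2\pi i\tr TZ}$.
\end{prop}
\begin{proof}
We explain how to read this from the cited results. The form $F_1$ has level $\Gamma(N)\cap\Gamma_1(p^e)$, for some $N$ prime to $p$ and some $e$, both depending only on $\cU$. So a multiple of it is a $p$-adic modular form on the component of the Igusa tower through the cusp $\infty$. There is a theta operator that multiplies its $T$-th coefficient by $P(T)$. At an ordinary CM point of the tower, the theta operator and the Maass--Shimura operator have the same values when expressed in an algebraic basis of differentials.

Our point $(\delta1_n,\varsigma_p)$ comes from the modular curve, through $\SL_2\subset H^1$. The first column of $\varsigma_p$ is an eigenvector for the complex multiplication on the elliptic curve with period $\delta$. For one choice of $\delta_p$ it spans the multiplicative part of the $p$-divisible group. The point then lifts to a $\mathbb W$-point of the Igusa tower of the modular curve. That tower is irreducible, so it maps to the component through $\infty$.

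The complex, algebraic and canonical $p$-adic bases of differentials at our point are all induced from the elliptic curve. They therefore differ by scalars on each of the two eigenspaces of $\cK$, which gives $c_1$ and $c_2$. Finally, by the $q$-expansion principle \cite[Chapter 8]{Hid}, the $p$-adic modular forms on this component embed isometrically in $\mathbb W^\cT$. By the Hahn--Banach theorem over $\mathbb W[1/p]$, evaluation at our point extends to a $\mathbb W$-linear map $\mathbb W^\cT\to\mathbb W$. Its restriction is $\ev$.
\end{proof}

We identify $H(\bQ_p)$ with $\GL_{2n}(\bQ_p)$, and $\Her_n(\bQ_p)$ with $M_n(\bQ_p)$, by $\delta\mapsto\delta_p$. Then
\begin{equation}\label{eq:levi}
(g_1,g_2)\,\varsigma_p=\varsigma_p\,\mathrm{diag}(g_1,g_2).
\end{equation}

\subsection{The choices at the auxiliary primes}\label{sec:choices}
Since $\cK\ne\bQ(\sqrt{-2})$, there is a split prime $p_1\equiv5\bmod 8$ with $p_1>5$ and $p_1\notin S$. Let $\chi$ be the quadratic character modulo $p_1$.

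Put $L=9D(p_1^2-1)$, and let $c$ be an odd integer congruent to $2$ modulo the odd part of $L$. The quadratic character of $\cK$ is odd, so it takes the value $1$ at $c$ or at $-c$. Choose a large prime $p_2\notin S$ in that class modulo $L$, with $p_2\equiv4\bmod p_1$. Then $p_2$ is split and $\chi(p_2)=1$. Moreover $p_2^2-1$ is congruent to $3$ modulo the odd part of $L$ and to $15$ modulo $p_1$, while $\frac12(p_1^2-1)\equiv4\bmod8$. So \eqref{eq:gcd} holds. Put $\cP=\{p_1,p_2\}$, and fix $\iota_{p_1}$ and $\iota_{p_2}$.

Let $\psi_0$ be an automorphic character of $\U(1)$ of positive weight, trivial on the maximal compact subgroup of $\U(1)(\bA_f)$. Let $h_0$ be the class number of $\U(1)$, and put $\psi=\psi_0^{h_0(p_1-1)(p_2-1)}$. For $x\in\U(1)(\bA_f^\cP)$, the value $\psi_0(x)^{h_0}$ is an element of $\cK$ that is a unit above $\cP$. Hence, for $p\in\cP$,
\begin{equation}\label{eq:psi}
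\iota_p\psi(x)\in1+p\bZ_p\qquad\text{and}\qquad(p-1)\mid M .
\end{equation}

For $\epsilon\in\{1,\chi\}$ and $p\in\cP$, define $\phi_p^\epsilon$ on $M_n(\bQ_p)$ to be zero outside $\GL_n(\bZ_p)$, and on $\GL_n(\bZ_p)$ put
\[
\phi^\epsilon_{p_1}(T)=\epsilon\big(D^{(n-1)/2}\det T\big),\qquad\phi^\epsilon_{p_2}(T)=1 .
\]
Let $\cD_p^\epsilon$ be the linear combination of the $R(u(x))$, $x\in p^{-1}M_n(\bZ_p)/M_n(\bZ_p)$, that multiplies the $T$-th Fourier coefficient by $\phi_p^\epsilon(T)$ in all components with $h_p=1$. Put $\varsigma=\varsigma_{p_1}\varsigma_{p_2}$ and
\[
\FF_f^\epsilon=R(\varsigma)\,\cD^\epsilon_{p_1}\cD^\epsilon_{p_2}\FF_f .
\]
These forms have a common level, independent of $k$ and $f$.

\subsection{The doubling integral}
Fix an admissible pair $(k_0,r_0)$ with $4\mid k_0$ and $k_0>n+1$. In this subsection $\kappa$ and $j$ refer to this pair, and $s=\frac{k_0-1}2>\frac n2$. Regard $\epsilon$ as an idele class character, and let $I(s,\epsilon)$ be the normalized induction from $Q$ of $m(t)\mapsto\epsilon(\mathrm N\det t)|\det t|^s_{\bA_\cK}$. Define a section $\Phi^\epsilon$ as follows.
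\begin{itemize}
\item At $\infty$ it is the holomorphic section of weight $\kappa$.
\item At $\ell\notin\cP$ it is the normalized $H(\bZ_\ell)$-invariant section.
\item At $p\in\cP$ it is supported on the big cell, and $\Phi_p^\epsilon(Ju(x))=\hat\phi_p^\epsilon(x)$. The Fourier transform is normalized so that the $T$-th Whittaker integral at the identity is $\phi_p^\epsilon(T)$.
\end{itemize}
The Siegel Eisenstein series $E(\Phi^\epsilon)$ converges absolutely and is a form of weight $\kappa$. Put $\EE^\epsilon=R(\varsigma)E(\Phi^\epsilon)$.

\begin{lem}\label{lem:eis}
Let $f=E_{k_0}$. There is $c_\epsilon\neq0$ such that $(\EE^\epsilon)_h=c_\epsilon\,\epsilon(c(h))\,(\FF_f^\epsilon)_h$ for all $h\in H(\bA_f^\cP)$.
\end{lem}
\begin{proof}
Only the big cell contributes to the Fourier coefficients of $E(\Phi^\epsilon)_h$, so they are products of local integrals. They vanish unless $T>0$ and $T\in\GL_n(\bZ_p)$ for $p\in\cP$. Up to nonzero constants independent of $T$ and $h$, with nonzero product, the factor at $\infty$ is $\det(T)^{2s}$, the factor at $\cP$ is $\epsilon(|\gamma(T)|)$, and the factor at $\ell\notin\cP$ is
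\[
\mathbf e(\tr Tx_\ell)\,c(h_\ell)^{-n/2}\,X_\ell^{-\ord_\ell\gamma(T)}\,\tilde F_\ell(t_\ell^*Tt_\ell,X_\ell),\qquad X_\ell=\epsilon(\ell)\ell^s .
\]
The product is \eqref{eq:ikeda} with $\alpha_\ell=\epsilon(\ell)\ell^s$. By \eqref{eq:parity}, it is a constant times $\epsilon(c(h))$ times the $T$-th coefficient of $(\cD^\epsilon_{p_1}\cD^\epsilon_{p_2}\FF_f)_h$. Since $\varsigma\in H^1(\bA_f)$, the identity between the components at $h$ implies the one at $h\varsigma$.
\end{proof}

\begin{prop}\label{prop:doubling}
There is $\sigma\in\bC[H(\bQ_S)]$ such that $I_{r_0}(R(\sigma)\EE^\epsilon)\neq0$ for both $\epsilon$.
\end{prop}
\begin{proof}
Since $V_1$ is anisotropic, $G(\bQ)\times1$ acts simply transitively on $Q(\bQ)\backslash H(\bQ)$. So the period unfolds to a product of local doubling integrals
\[
Z_v=\int_{G(\bQ_v)}\Phi'_v((g,1))\,\big(\pi_{r_0,v}(g)\varphi_v,\varphi_v\big)\,dg,
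\]
where $\Phi'$ is obtained from $\Phi^\epsilon$ by applying $R(\sigma\varsigma)$ and the operator with symbol $P\det^j$. Outside $S\cup\cP\cup\{\infty\}$, the product is a ratio of absolutely convergent Euler products \cite{PSR,JSLi}, and it is nonzero.

At $\infty$, formula \eqref{eq:Kaction} and Schur orthogonality show that $Z_\infty$ is a nonzero multiple of $\langle P\det^j,1\rangle$. Up to a positive constant,
\[
\det(1+W)^{-\kappa}=\int_{T>0}e^{-\tr T(1+W)}\det(T)^{\kappa-n}\,dT .
\]
Since $P\det^j$ is homogeneous and positive on $T>0$, we get $Z_\infty\ne0$.

Let $p\in\cP$. With $x_0=(2\delta_p)^{-1}$, the element $\varsigma_p$ lies in $u(M_n(\bZ_p))Ju(x_0)$, and
\[
Ju(x_0)\,\mathrm{diag}(g,1)=\mathrm{diag}(1,g)\,Ju(g^{-1}x_0).
\]
Using \eqref{eq:levi} and replacing $g$ by $g^{-1}$, we find
\[
Z_p=\int_{\GL_n(\bQ_p)}\hat\phi_p^\epsilon(x_0g)\,\epsilon_p(\det g)\,|\det g|^{s+n/2}\,\big(\pi_{r_0,p}(g^{-1})\varphi_p,\varphi_p\big)\,dg .
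\]
This is a Godement--Jacquet integral at $s+\frac12$. Its $\gamma$-factor is finite and nonzero there, because $\pi_p$ is tempered and $s>\frac12$. The other side of the local functional equation \cite{GJ} is the integral of a nonzero constant over $\GL_n(\bZ_p)$, because $\varphi_p$ is spherical. So $Z_p\neq0$.

For $\ell\in S$, a section supported on $Q(\bQ_\ell)$ times a small neighborhood of $1$ in $G(\bQ_\ell)\times1$ gives a nonzero integral. Since $s>\frac n2$, the representation $I_\ell(s,\epsilon)$ is irreducible \cite{KS}, so it is generated by $\Phi_\ell^\epsilon$. Hence $\sigma\mapsto\prod_{\ell\in S}Z_\ell$ is a nonzero linear form for each $\epsilon$. Choose $\sigma$ outside the two kernels.
\end{proof}

\subsection{Interpolating the periods}
Fix such a $\sigma$. Apply Lemma \ref{lem:finite} with a group $\cU$ that fixes both $\EE^\epsilon$ and all $\FF_f^\epsilon$. For admissible $(k,r)$, and for $f\in\cF_k$ either cuspidal or equal to $E_{k_0}$, define the complex number
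\[
\vartheta^\epsilon(f,r)=\sum_i\epsilon(c(h_i))\,\psi(x_i)^r\,\big\langle P_i{\det}^j,(\FF_f^\epsilon)_{h_i}\big\rangle .
\]
Then $\vartheta^1(f,r)=I_r(R(\sigma)\FF^1_f)$. By Lemma \ref{lem:eis} and Proposition \ref{prop:doubling},
\begin{equation}\label{eq:seed}
\vartheta^1(E_{k_0},r_0)\,\vartheta^\chi(E_{k_0},r_0)\neq0 .
\end{equation}

\begin{prop}\label{prop:interp}
For each $p\in\cP$ there are $p$-adic Hecke functions $\theta_p^\epsilon$ such that $\iota_p\vartheta^\epsilon(f,r)$ is a nonzero multiple of $\theta^\epsilon_p(f,r)$ wherever the former is defined. Moreover $\theta_{p_1}^\chi$ is the twist of $\theta_{p_1}^1$.
\end{prop}
\begin{proof}
Let $q$ be the other prime in $\cP$, and write $R(\varsigma_q)\cD_q^\epsilon=\sum_\nu d_\nu R(y_\nu)$ with $y_\nu\in H(\bQ_q)$. Apply Proposition \ref{prop:katz} to the forms $R(h_iy_\nu)\cD_p^\epsilon\FF_f$, which have a common level. By \eqref{eq:j}, $\det(T)^{k/2+j}=\det(T)^{a_n}(\det(T)^M)^r$. So Lemma \ref{lem:B} gives
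\[
\iota_p\vartheta^\epsilon(f,r)=c_1^\kappa c_2^{d+nj}\ev\big((\beta^\epsilon_T(f,r))_T\big).
\]
Here $\beta_T^\epsilon=0$ unless $T>0$ and $T\in\GL_n(\bZ_p)$, and in that case (omitting $\iota_p$)
\[
\beta_T^\epsilon=\sum_{i,\nu}d_\nu\,\epsilon(c(h_i))\,\phi_p^\epsilon(T)\det(T)^{a_n}P_i(T)\,\big[\psi(x_i)\det(T)^M\big]\,B_{h_iy_\nu,T}.
\]
The brackets are elements of $\Delta$ by \eqref{eq:psi}. By Lemma \ref{lem:B}, a fixed power of $p$ multiplies all the $\beta_T^\epsilon$ into $\cO_E[\Delta][b_\ell:\ell\ne p]$, for a fixed finite extension $E$. This proves the first assertion.

If $p=p_1$, the $d_\nu$ and $y_\nu$ do not depend on $\epsilon$, and $\chi(c(h_iy_\nu))=\chi(c(h_i))$ because $\chi(p_2)=1$. The second assertion then follows from \eqref{eq:parity}.
\end{proof}

\subsection{The main result}
Combining Theorem \ref{thm:zeroone} with Propositions \ref{prop:residue} and \ref{prop:interp}, we obtain:

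\begin{thm}\label{thm:main}
Let $\cK\neq\bQ(\sqrt{-2})$, let $n$ be odd, and let $\pi$ be tempered at every prime. There is a constant $C=C(\pi,\mathfrak c)$ such that, among the normalized eigenforms $f\in S_k(\SL_2(\bZ))$ of any weight $k$:
\begin{enumerate}
\item for each $\xi\in\Xi$ that dominates $k$, at most $C$ have $L^S(\frac12,\pi\times f\times\xi)=0$;
\item at most $C$ have $L^S(\frac12,\pi\times f\times\xi)=0$ for infinitely many $\xi\in\Xi$.
\end{enumerate}
\end{thm}
\begin{proof}
Replacing $(\pi,\xi)$ by $(\pi^\vee,\xi^{-1})$ preserves the $L$-function and exchanges the two conditions in \eqref{eq:dom}. So it suffices to treat the first. The group $\psi^{\bZ}$ has finite index in $\Xi$. After replacing $\pi$ by each of finitely many twists, all unramified outside $S$, we may assume $\xi=\psi^r$. The first condition in \eqref{eq:dom} then says that $(k,r)$ is admissible.

Let $\cW$ be the set of admissible pairs. In it $k$ is unbounded, and each $r$ occurs finitely often. Put $\Theta_i=\theta_{p_i}^1\theta_{p_i}^\chi$. By Proposition \ref{prop:interp}, both $\Theta_1$ and $\Theta_2$ vanish exactly where $\vartheta^1\vartheta^\chi$ does, on the domain of the latter. By \eqref{eq:seed}, $\Theta_1$ is not identically zero. So Theorem \ref{thm:zeroone} shows that, for $(k,r)\in\cW$, we have $\vartheta^1(f,r)\neq0$ for all but a bounded number of $f$.

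For such a cusp form $f$, the period $I_r(R(\sigma)\FF_f^1)$ is nonzero. Fixing $g_1$ in its definition, we see that $\pi_r$ satisfies the hypothesis of Proposition \ref{prop:residue}. So $L^S(\frac12,\pi\times f\times\psi^r)\neq0$. This proves (1).

For fixed $f$, Lemma \ref{lem:lift} shows that $\theta^1_{p_1}(f,r)$ is a power series in $(1+p_1)^r-1$ with bounded coefficients in a discretely valued field. If it has infinitely many zeros, it vanishes for all $r$. We have just seen that this happens for a bounded number of $f$ in each weight. This proves (2).
\end{proof}

\subsection{General linear groups}
\begin{proof}[Proof of Corollary \ref{coro:GL}]
As before, we treat the first condition in \eqref{eq:dom}. The representation $\Pi$ is tempered \cite{Car}, and it is conjugate orthogonal because the $a_i$ are distinct integers. We use the multiplicity formula for generic parameters of unitary groups \cite[Theorem 1.7.1]{KMSW}: a member of the global packet is automorphic when the product of its local characters is trivial on the global component group. This condition always holds on the center of the dual group.

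If $n$ is odd, there is no further condition. So $\Pi$ is the base change of a tempered $\pi$ on $G$, and Theorem \ref{thm:main} applies.

If $n$ is even, consider the parameter $\Pi\boxplus\tilde\xi_0$ for the definite group in $n+1$ variables, where $\xi_0$ has weight greater than $a_1$. There is one condition, on the element that is $-1$ on $\Pi$ and $1$ on $\tilde\xi_0$. The character of the compact real form alternates along the ordered weights, so it takes the value $(-1)^{n/2}$ on this element. The group is quasi-split at all finite places, and the generic members of the local packets give the value $1$. This suffices if $4\mid n$. Otherwise we take the other member of the packet at a non-split place where $\Pi$ is square-integrable. Theorem \ref{thm:main} now applies to
\[
L^S\big(s,(\Pi\otimes\tilde\xi)\times\tau_f\big)\,L^S\big(s,\tau_f\otimes\tilde\xi_0\tilde\xi\big).
\]
Both factors are holomorphic at $\frac12$, so the first is nonzero whenever the product is. In either case, the omitted Euler factors are finite and nonzero at $\frac12$ by temperedness.
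\end{proof}

\end{document}
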